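\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\dt}{\partial_t}
\newcommand{\Of}{\Omega_{\rm f}}
\newcommand{\Os}{\Omega_{\rm s}}
\newcommand{\Sf}{\Sigma_{\rm f}}
\newcommand{\Ss}{\Sigma_{\rm s}}
\newcommand{\rf}{\rho_{\rm f}}
\newcommand{\rs}{\rho_{\rm s}}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\cF}{\mathcal F}
\newcommand{\tn}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}
\title{The Euler equations coupled to a nonlinear elastic solid}
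\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove local existence and uniqueness of smooth solutions to the free boundary problem that couples an ideal fluid to a hyperelastic solid of full dimension. The fluid may be compressible or incompressible and may carry vorticity. There is no viscosity, damping or surface tension, and the fluid slides along the solid. Our only structural hypothesis is a local stability condition. For an isotropic solid, it says that the slip speed is below an explicit critical value, which exceeds the Rayleigh speed. We show that this value is sharp for the linearized equations. The proof builds on the weak dissipativity of Iguchi and Lannes: after integration in space and time, the work of the pressure is the variation of a boundary energy. The slip makes this energy indefinite, but the elastic energy compensates for it in a suitable moving frame. A change of unknowns gives constant coefficients to the coupling, and the vorticity is recovered without loss of derivatives. We conclude with the Nash--Moser theorem.
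\end{abstract}

\section{Introduction}
\subsection{General setting}
A liquid in a thick elastic vessel, the core of a planet inside its mantle, and a fast flow along a compliant wall are all situations where an elastic solid meets a fluid whose viscosity is commonly neglected. One then has to solve the Euler equations on one side of a free interface and the equations of nonlinear elastodynamics on the other. The normal velocity and the traction are continuous across the interface. The tangential velocity has a jump, which we call the \emph{slip}.

Between two fluids, such a jump produces the Kelvin--Helmholtz instability. The elasticity of the solid opposes it. However, unlike surface tension or the bending of a plate, it provides a restoring force of the \emph{same} order as the destabilizing one, so that well-posedness must depend on the size of the slip. Even in the stable range the interface carries surface waves, and the boundary conditions are not strictly dissipative.

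Our starting point is the work of Iguchi and Lannes \cite{IL} on shallow water waves around a fixed obstacle, another problem in which a hyperbolic system is coupled to an ideal flow in a neighboring region. The boundary term in their energy estimate has no sign. They observed that it is nevertheless \emph{weakly dissipative}: once integrated in space and time, it yields a positive boundary energy, expressed through a Dirichlet-to-Neumann map. To exploit this at higher order, they chose unknowns for which the boundary conditions have constant coefficients, and recovered the missing derivatives from the vorticity. We adapt this strategy in three steps.
\begin{enumerate}
\item[(i)] \emph{Reduction to a potential.} We integrate the linearized momentum equation along the fluid trajectories. The fluid is then described by a scalar potential, up to terms that we later treat by iteration.
\item[(ii)] \emph{Choice of a frame.} The boundary energy contains an indefinite term proportional to the slip, and it depends on the frame in which it is measured. We use a frame that slides along the interface relative to both media, chosen so that the sum of the boundary and elastic energies is coercive.
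\item[(iii)] \emph{Choice of the unknowns.} We replace the displacements by their Piola transforms. In the moving frame the coupling terms are then independent of time, so the estimates can be differentiated in time.
\end{enumerate}

The outcome is Theorem \ref{th:main}: in every dimension $d\ge2$, smooth compatible data of any size that satisfy a local stability condition generate a unique smooth solution for a short time. No Rayleigh--Taylor sign condition is needed. Theorem \ref{th:crit} computes the critical slip speed for isotropic solids, and shows that modes with arbitrarily large growth rates appear beyond it.

\subsection{Related results}
For a \emph{viscous} fluid, local well-posedness with a quasilinear elastic solid was proved by Coutand and Shkoller \cite{CS}; see \cite{BG} for compressible fluids. In these works the fluid adheres to the solid, and parabolic smoothing is essential.

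For an ideal fluid, the nonlinear theory has concerned structures of codimension one, such as plates, beams and elastic sheets; see \cite{AS,KT} and the recent preprint \cite{WY}. The structure then contributes a term of higher order than the slip. Other works study vortex sheets and free surfaces in neo-Hookean elastodynamics \cite{LWZ,CHWWY,Tr}. They impose that the columns of the deformation gradient be tangent to the interface. This gradient is then singular there, which excludes the solids considered here.

For a solid of full dimension and an ideal fluid, the linearization around a state without slip is studied in seismology \cite{HHP}, and normal modes with slip are a classical topic in the theory of compliant walls \cite{Be,DWT}. The nonlinear equations, and the use of particle relabeling to handle the slip, can be found in \cite{ACVT}, without an existence theory. To our knowledge, local existence for the nonlinear problem has remained open, even for irrotational flows or small data.

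Besides \cite{IL}, we borrow the following tools. Estimating time derivatives first and space derivatives by ellipticity is the method of \cite{SN,Ko} for the traction problem in elastodynamics; see also \cite{Se} for linear problems of variational type. We use the good unknown of Alinhac \cite{Al}, and step (i) is a linearized form of Weber's transformation. Lagrangian coordinates were combined with the Nash--Moser theorem by Lindblad \cite{Li} for liquids with a free surface. Because we rely on that theorem, we work with $C^\infty$ data and do not address the minimal Sobolev regularity.

\subsection{Organization of this article}
Section \ref{sec:model} presents the equations and the stability condition, and parametrizes the configurations by a linear space. Section \ref{sec:prelim} collects norms and elliptic estimates. In Section \ref{sec:transf} we linearize the equations and introduce the new unknowns. The linear problem is solved in Section \ref{sec:lin}, which contains the weak dissipativity argument. The main theorem is stated and proved in Section \ref{sec:main}, and the critical slip speed is computed in Section \ref{sec:crit}.

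\section{Modeling}\label{sec:model}
We write the equations in Lagrangian form in Section \ref{sec:eq} and state the stability condition in Section \ref{sec:stab}. In Section \ref{sec:param} we solve the constraint that keeps the two media in contact.

\subsection{The equations}\label{sec:eq}
At $t=0$ the fluid and the solid occupy disjoint bounded open sets $\Of,\Os\subset\R^d$ with smooth boundaries, and $\Of$ is connected. The interface $\Gamma=\partial\Of\cap\partial\Os$ is a nonempty union of components of both boundaries. The set $\Sf=\partial\Of\setminus\Gamma$ is a rigid wall and $\Ss=\partial\Os\setminus\Gamma$ is free of traction; either may be empty. We denote by $N$ a unit normal, pointing out of $\Os$ on $\partial\Os$.

Particles are labeled by their initial position $y$. The unknowns are the position $\psi(t,y)$ and pressure $p(t,y)$ of the fluid particles, and the position $\eta(t,y)$ of the solid particles. With $\cof F=(\det F)F^{-{\rm T}}$, the equations are
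\begin{align}
&\rf(\psi_{tt}-\mathbf g)+\cof(\nabla\psi)\nabla p=0,\qquad \det\nabla\psi-\mathcal J(y,p)=0&&\text{in }\Of,\label{fluid}\\
&\rs(\eta_{tt}-\mathbf g)-\dv W_F(y,\nabla\eta)=0&&\text{in }\Os.\label{solid}
\end{align}
Here $\mathbf g\in\R^d$ is the gravity and the initial densities $\rf(y),\rs(y)$ are smooth and positive. The stored energy $W(y,F)$ is smooth for $F$ near $I$; it accounts for the initial strain of the solid. We consider two kinds of fluids, distinguished by an index $\iota$:
\begin{itemize}
\item $\iota=0$ (incompressible): $\mathcal J\equiv1$;
\item $\iota=1$ (compressible): $\mathcal J$ is smooth near the graph of a smooth function $p_0$, with $\mathcal J(y,p_0(y))=1$ and $\partial_p\mathcal J<0$.
\end{itemize}
The dependence of $\mathcal J$ on $y$ allows for a variable entropy. We put $\kappa=-\partial_p\mathcal J(y,p)$ and write its initial value as $\kappa_0=1/(\rf c_{\rm f}^2)$, where $c_{\rm f}\in(0,\infty]$ is the sound speed.

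The kinematic conditions are
\begin{equation}\label{kin}
\psi(t,\Gamma)=\eta(t,\Gamma),\qquad \psi(t,\Sf)=\Sf,
\end{equation}
so that $\sigma=\eta^{-1}\circ\psi$ is a diffeomorphism of $\Gamma$. With $P=p\circ\sigma^{-1}$ on $\Gamma$ and $P=0$ on $\Ss$, the balance of forces reads
\begin{equation}\label{dyn}
W_F(y,\nabla\eta)N+P\cof(\nabla\eta)N=0\quad\text{on }\partial\Os.
\end{equation}
Finally, we prescribe
\begin{equation}\label{init}
(\psi,\psi_t)_{|t=0}=({\rm id},v_{\rm f}),\qquad(\eta,\eta_t)_{|t=0}=({\rm id},v_{\rm s}).
\end{equation}

\begin{definition}\label{def:comp}
Smooth data $(v_{\rm f},v_{\rm s})$ are \emph{compatible} if there is a smooth triple $(\psi,p,\eta)$ satisfying \eqref{kin} and \eqref{init} for which the left-hand sides of \eqref{fluid}, \eqref{solid} and \eqref{dyn} vanish to infinite order at $t=0$.
\end{definition}

This condition is clearly necessary for the existence of a smooth solution.

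\begin{lemma}\label{lem:taylor}
The Taylor coefficients of $(\psi,p,\eta)$ at $t=0$ are determined by the data and depend continuously on them in $C^\infty$.
\end{lemma}
\begin{proof}
For $\eta$, and for $(\psi,p)$ when $\iota=1$, this follows by differentiating the interior equations. Let $\iota=0$, and suppose that $\dt^j\psi$ is known at $t=0$ for $j\le n+1$, and $\dt^jp$ for $j<n$. Then \eqref{fluid} determines $\rf\dt^{n+2}\psi+\nabla\dt^np$ and $\dv\dt^{n+2}\psi$. Moreover, \eqref{kin} determines $N\cdot\dt^{n+2}\psi$ on $\Sf$, and \eqref{dyn} determines $\dt^np$ on $\Gamma$. Thus $\dt^np$ solves an elliptic problem with Dirichlet data on $\Gamma\neq\emptyset$ and Neumann data on $\Sf$, and $\dt^{n+2}\psi$ follows.
\end{proof}

\subsection{The stability condition}\label{sec:stab}
For compatible data, the initial slip $U=v_{\rm f}-v_{\rm s}$ is tangent to $\Gamma$, and the initial value of $P$ is $P_0=-N\cdot W_F(y,I)N$. For $y\in\partial\Os$ we put $\Pi^\pm=\{x\in\R^d\,|\,\pm x\cdot N(y)>0\}$ and
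\begin{equation}\label{defA}
\mathbb A_y[G]=W_{FF}(y,I)[G,G]+P_0(y)\bigl((\tr G)^2-\tr G^2\bigr).
\end{equation}
In the integrals below the coefficients are frozen at $y$, and $z\in C_c^\infty(\R^d;\R^d)$ and $\varphi\in C_c^\infty(\R^d)$ are arbitrary.

\begin{assumption}\label{ass}
\begin{enumerate}
\item[(i)] $W_{FF}(y,I)[G,G]>0$ for $y\in\overline{\Os}$ and $G$ of rank one.
\item[(ii)] For each $y\in\Ss$ there is $c>0$ such that $\int_{\Pi^-}\mathbb A_y[\nabla z]\ge c\int_{\Pi^-}|\nabla z|^2$.
\item[(iii)] For each $y\in\Gamma$ there are a tangent vector $V$ and $c>0$ such that
\begin{multline}\label{stab}
\int_{\Pi^-}\bigl(\mathbb A_y[\nabla z]-\rs|V\cdot\nabla z|^2\bigr)+\int_{\Pi^+}\bigl(\rf^{-1}|\nabla\varphi|^2-\kappa_0|(U-V)\cdot\nabla\varphi|^2\bigr)\\
+2\int_{\partial\Pi^+}(z\cdot N)\,(U-V)\cdot\nabla\varphi\ \ge\ c\int_{\Pi^-}|\nabla z|^2+c\int_{\Pi^+}|\nabla\varphi|^2.
\end{multline}
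\end{enumerate}
\end{assumption}

Conditions (i) and (ii) are the usual ones for the traction problem. In (iii), $V$ is the velocity of the frame relative to the solid. The inequality \eqref{stab} is stable under small changes of the coefficients, and its left-hand side is concave in $V$. By a partition of unity we can therefore choose $V$ as a smooth tangent field on $\Gamma$, which we fix from now on.

\begin{remark}
With $V=U$, condition (iii) reduces to the coercivity of $\int_{\Pi^-}(\mathbb A_y[\nabla z]-\rs|U\cdot\nabla z|^2)$. For an isotropic solid this means that the slip is slower than Rayleigh waves, whatever the fluid. In particular, (iii) holds for small slip as soon as the inequality in (ii) holds on $\Gamma$.
\end{remark}

\subsection{Parametrization of the configurations}\label{sec:param}
Let $\pi$ be the orthogonal projection onto $\Gamma$, and let $0\le\zeta\le1$ be a cutoff equal to $1$ near $\Gamma$ and supported in a thin collar of $\Gamma$. For a function or vector field $v$ on $\Gamma$ we put $\bar v=\zeta\,v\circ\pi$. Let $E$ be a Seeley extension operator from $\overline{\Os}$ to $\overline{\Of}$ whose values vanish near $\Sf$.

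Let $\mathbb X$ be the space of smooth triples $\bx=(\eta,\beta,p)$ on $[0,T]$, where $\beta$ is a vector field on $\overline{\Of}$ tangent to $\partial\Of$. Given $\bx$, we define
\[
\Phi={\rm id}+E(\eta-{\rm id}),\qquad Y_t=\beta\circ Y,\quad Y(0)={\rm id},\qquad\psi=\Phi\circ Y.
\]
Then \eqref{kin} holds and $\sigma=Y_{|\Gamma}$. Conversely, any smooth motion that satisfies \eqref{kin} and \eqref{init} has this form for a short time, with $Y=\Phi^{-1}\circ\psi$. We denote by $\cF(\bx)$ the list of the left-hand sides of \eqref{fluid}, \eqref{solid} and \eqref{dyn}. The triple in Definition \ref{def:comp} gives an approximate solution $\bx^{\rm a}\in\mathbb X$, for which $\beta(0)=U$ on $\Gamma$.

\section{Notations and preliminary results}\label{sec:prelim}
We introduce weighted norms adapted to tame estimates in Section \ref{sec:norms}. In Section \ref{sec:ell} we turn Assumption \ref{ass} into a G\aa rding inequality and recall two elliptic estimates.

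\subsection{Function spaces}\label{sec:norms}
A smooth function is \emph{flat} if it vanishes to infinite order at $t=0$. We write $\dt^{-1}g=\int_0^tg$. The letter $\bc$ stands for the finite list of coefficients of the linear problems below, and $|\bc|_k=1+\|\bc\|_{C^k}$. We fix $K\ge|\bc|_4$. The constants in $\lesssim$ may depend on $K$, on the order of the estimate and on the objects fixed in Section \ref{sec:model}. They do not depend on higher norms of $\bc$, nor on the parameter $\lambda\ge1$.

For a flat function $g$ we set
\[
\|g\|_k=\sum_{|\alpha|\le k}\|e^{-\lambda t}\partial_{t,y}^\alpha g\|_{L^2_{t,y}}\quad(k\geq0),\qquad \tn g_k=\sum_{j=1}^k|\bc|_{k-j+4}\|g\|_j\quad(k\ge1).
\]
The elementary bounds $\|g\|_0\le\lambda^{-1}\|g_t\|_0$ and $\sup_te^{-\lambda t}\|g(t)\|_{L^2}\le\lambda^{-1/2}\|g_t\|_0$ will be used freely. The first one gives
\begin{equation}\label{N1}
\|\dt^{-1}g\|_k\lesssim\lambda^{-1}\|g\|_k,\qquad|\bc|_{k-j+3}\|g\|_j\lesssim\lambda^{-1}\tn g_k\quad(0\le j<k).
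\end{equation}
By interpolation, $|\bc|_{i+4}|\bc|_{j+4}\lesssim|\bc|_{i+j+4}$. Hence, for any coefficient $c$,
\begin{equation}\label{N2}
|\bc|_{k-j+4}\tn g_j\lesssim\tn g_k\quad(1\le j\le k),\qquad\tn{cg}_k\lesssim\tn g_k.
\end{equation}
In particular, if $\|g\|_j\lesssim A\tn h_j$ for $1\le j\le k$, then $\tn g_k\lesssim A\tn h_k$.

For a pair $u=(\varphi,z)$, with $\varphi$ scalar on $\Of$ and $z$ vector valued on $\Os$, we use at each time the seminorms
\[
|u|=\|z\|_{L^2}+\iota\|\varphi\|_{L^2},\qquad[u]=|u|+\|\nabla z\|_{L^2}+\|\nabla\varphi\|_{L^2}.
\]
We also put $\|u\|_k=\|z\|_k+\|\nabla\varphi\|_{k-1}+\iota\|\varphi\|_k$ for $k\ge1$, and define $\tn u_k$ accordingly.

\subsection{Elliptic estimates}\label{sec:ell}
Let $b=\overline{U-V}$. This vector field is defined on both sides of $\Gamma$, is tangent to all the boundaries, and does not depend on time. We extend $\mathbb A$ to $\Os$ by using $\bar P_0$ in \eqref{defA}, and put
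\begin{multline*}
a_0(u)=\int_{\Os}\bigl(\mathbb A[\nabla z]-\rs|\bar V\cdot\nabla z|^2\bigr)+\int_{\Of}\bigl(\rf^{-1}|\nabla\varphi|^2-\kappa_0|b\cdot\nabla\varphi|^2\bigr)\\+2\int_\Gamma(z\cdot N)\,b\cdot\nabla\varphi.
\end{multline*}
The last integral is a duality bracket in $H^{\pm1/2}(\Gamma)$, so that $|a_0(u)|\le C[u]^2$.

\begin{lemma}\label{lem:garding}
If the collar is thin enough, there are $c,C>0$ such that $a_0(u)\ge c[u]^2-C|u|^2$ for all $u\in H^1$.
\end{lemma}
\begin{proof}
Flatten $\Gamma$ locally and reflect $\varphi$ to the solid side. For scalar functions and $i<d$ we have
\begin{equation}\label{null}
\int_{x_d=0}h\,\partial_i\varphi=\int_{x_d<0}(\partial_dh\,\partial_i\varphi-\partial_ih\,\partial_d\varphi).
\end{equation}
Up to lower order terms, $a_0$ thus becomes the volume integral of a quadratic form in $\nabla u$. When its coefficients are frozen at a boundary point, it is coercive by Assumption \ref{ass}.

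Taking functions supported in the open half-spaces in \eqref{stab}, we see that the two volume integrands satisfy the strict Legendre--Hadamard condition on $\Gamma$. The term containing $\bar P_0$ vanishes on matrices of rank one, and $0\le\zeta\le1$. The condition therefore holds throughout a thin collar, and it holds elsewhere by (i). A partition of unity now gives
\begin{equation}\label{G0}
a_0(u)\ge c\|u\|_{H^1}^2-C\|u\|_{L^2}^2,
\end{equation}
which is the result if $\iota=1$.

Let $\iota=0$, so that $a_0$ ignores the mean of $\varphi$. If the lemma fails, there are $u_n=(\varphi_n,z_n)$ with $\int\varphi_n=0$, $[u_n]=1$ and $a_0(u_n)+n|u_n|^2\le1/n$. Along a subsequence, $u_n$ converges weakly in $H^1$ and strongly in $L^2$ to some $u=(\varphi,0)$. By \eqref{G0},
\[
a_0(u_n)=a_0(u_n-u)+a_0(u)+o(1)\ge c\|u_n-u\|_{H^1}^2+\int\rf^{-1}|\nabla\varphi|^2+o(1).
\]
Hence $\varphi=0$ and $u_n\to0$ in $H^1$, a contradiction.
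\end{proof}

Let $a$ be a bilinear form that has the same boundary term as $a_0$, smooth coefficients in the volume integrals and possibly lower order terms, and that satisfies \eqref{G0}. By \eqref{null}, the regularity theory of Neumann problems for coercive systems \cite[Chapter 4]{McL} applies to it. If $u\in H^1$ satisfies $a(u,u')=\int G\cdot u'+\int_\partial G^\partial\cdot u'$ for all $u'\in H^1$, where $\int_\partial$ runs over both boundaries, then for $n\ge2$
\begin{equation}\label{E1}
\|u\|_{H^n}\lesssim\|G\|_{H^{n-2}}+\|G^\partial\|_{H^{n-3/2}}+\sum_{1\le i<n}|\bc|_{n-i+2}\|u\|_{H^i}.
\end{equation}
We also use the div--curl estimate: for $M$ symmetric and uniformly positive on $\Of$, and $n\ge1$,
\begin{multline}\label{E2}
\|w\|_{H^n}\lesssim\|\dv w\|_{H^{n-1}}+\|\curl(Mw)\|_{H^{n-1}}+\|w\cdot N\|_{H^{n-1/2}(\partial\Of)}\\+\sum_{0\le i<n}|\bc|_{n-i+2}\|w\|_{H^i}.
\end{multline}
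In both cases the stated dependence on $\bc$ comes from the usual proof. One applies the lowest order estimate to tangential derivatives, recovers the normal derivatives from the equations, and bounds the commutators by Leibniz's rule and interpolation.

\section{Transformation of the linearized equations}\label{sec:transf}
We now linearize $\cF$ at a state $\bx$ close to $\bx^{\rm a}$, which need not be a solution. Variations are denoted by a dot, and $\xi=\dot\eta$.

Let $\Theta$ be the flow of $-b$; it does not depend on $\bx$. Let $\chi$ be the flow of $\bar\beta$ in $\overline{\Os}$, so that $\chi=\sigma$ on $\Gamma$. We relabel the solid by $X=\chi\circ\Theta$ and put $\Psi=\eta\circ X$. Then $\Psi=\psi\circ\Theta$ on $\Gamma$. With $J=\det\nabla\psi$ and $c_0=J^{-1}\nabla p$, the new unknowns are
\begin{equation}\label{new}
w=\cof(\nabla\psi)^{\rm T}\dot\psi,\qquad z=\cof(\nabla\Psi)^{\rm T}\,\xi\circ X,\qquad q=\dot p-c_0\cdot w.
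\end{equation}
Let $j_\Theta$ be the surface Jacobian of $\Theta_{|\Gamma}$, and put $\mathsf Tz=(j_\Theta^{-1}z\cdot N)\circ\Theta^{-1}$ on $\Gamma$.

\begin{proposition}\label{prop:lin}
For $T$ small and $\bx$ close to $\bx^{\rm a}$, \eqref{new} is a bijection between the flat variations $\dot\bx\in\mathbb X$ and the flat triples $(w,z,q)$ such that
\begin{equation}\label{L0}
w\cdot N=\mathsf Tz\quad\text{on }\Gamma,\qquad w\cdot N=0\quad\text{on }\Sf.
\end{equation}
The equation $D\cF(\bx)\dot\bx=f$ is equivalent to
\begin{gather}
Mw_{tt}+B_1w_t+B_0w+\nabla q-\kappa qc_0=f_1,\label{L1}\\
\dv w+\kappa(q+c_0\cdot w)=f_2,\label{L2}\\
\mathfrak s(z,z')+\int_\Gamma(q\circ\Theta)\,z'\cdot N=\int_{\Os}(F^0\cdot z'+F^1:\nabla z')\quad\text{for all }z'\in H^1(\Os),\label{L3}
\end{gather}
where $(f_1,f_2,F^0,F^1)$ depends linearly on $f$ and
\[
\mathfrak s(z,z')=\int_{\Os}M_{\rm s}(z_{tt}-2\mathbf v\cdot\nabla z_t)\cdot z'+\mathbb K[\nabla z,\nabla z']+\ell_1(z,z_t,\nabla z)\cdot z'+\ell_0(z):\nabla z'.
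\]
Here $\ell_0,\ell_1$ are linear, $M$, $M_{\rm s}$ and $\mathbb K$ are symmetric, and $\mathbf v$ is tangent to $\partial\Os$. For $\bx=\bx^{\rm a}$ and $t=0$,
\begin{equation}\label{t0}
M=\rf I,\qquad M_{\rm s}=\rs I,\qquad\mathbb K[G,G]=\mathbb A[G]-\rs|G\bar V|^2.
\end{equation}
\end{proposition}

\begin{proof}
\step1 The constraint. Write $\dot Y=D\circ Y$. Then
\[
\dot\psi=(E\xi+\nabla\Phi\,D)\circ Y,\qquad\dot\beta=D_t+\beta\cdot\nabla D-D\cdot\nabla\beta.
\]
The second relation is a bijection between flat tangent fields $D$ and flat tangent fields $\dot\beta$. By the first one, $D$ is tangent exactly when $\dot\psi-\xi\circ\sigma$ is tangent to $\psi(\Gamma)$ and $\dot\psi$ is tangent to $\Sf$. The vector $\cof(\nabla\Psi)N$ involves only tangential derivatives of $\Psi$, so it equals $j_\Theta(\cof(\nabla\psi)N)\circ\Theta$ on $\Gamma$. These tangency conditions are therefore \eqref{L0}.

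\step2 The fluid. Piola's identity gives $\dot J=\dv w$, whence \eqref{L2}. Let $G=(\nabla\psi)^{-{\rm T}}\nabla p$ be the Eulerian gradient of the pressure. Since $q$ is the variation of the pressure at a fixed position, $\dot G=(\nabla\psi)^{-{\rm T}}\nabla q+J^{-1}w\cdot\nabla G$. The variation of the momentum equation is thus
\[
\rf(J^{-1}\nabla\psi\,w)_{tt}+\cof(\nabla\psi)\nabla q+w\cdot\nabla G+(\dv w)G.
\]
We multiply by $J^{-1}(\nabla\psi)^{\rm T}$ and substitute $\dv w$ from \eqref{L2}. This gives \eqref{L1} with $M=\rf J^{-2}(\nabla\psi)^{\rm T}\nabla\psi$.

\step3 The solid. Varying $\psi=\eta\circ\sigma$ and $p=P\circ\sigma$ on $\Gamma$, we find
\[
\dot P=q\circ\sigma^{-1}+\xi\cdot(G\circ\sigma^{-1}).
\]
Let $\widetilde{\mathbb A}=W_{FF}(y,\nabla\eta)+\bar P\det''(\nabla\eta)$, which is symmetric. The variation of \eqref{dyn} is $(\widetilde{\mathbb A}\nabla\xi)N+\dot P\cof(\nabla\eta)N$. By Piola's identity, $\dv(\det''(\nabla\eta)\nabla\xi)=0$. The variation of \eqref{solid} is therefore $\rs\xi_{tt}-\dv(\widetilde{\mathbb A}\nabla\xi)$ plus a first order term.

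We test these equations with a field $\xi'$, related to $z'$ as in \eqref{new}, and change variables by $X$. Nanson's formula turns the integral containing $q$ into the one in \eqref{L3}. The remaining boundary integrals contain no derivative of $\xi$ or $\xi'$, and the divergence theorem puts them into $\ell_0$, $\ell_1$, $F^0$ and $F^1$.

The time derivative becomes $\dt-\mathbf v\cdot\nabla$, where $\mathbf v=(\nabla X)^{-1}X_t$ is tangent to $\partial\Os$. We may thus integrate $(\mathbf v\cdot\nabla)^2$ by parts without boundary terms, and we include the result in $\mathbb K$. This gives \eqref{L3}. Finally, for $\bx=\bx^{\rm a}$ and $t=0$, all the maps are the identity and $\mathbf v=\bar U-b=\bar V$, which proves \eqref{t0}.
\end{proof}

\section{Well-posedness of the linearized problem}\label{sec:lin}
In Section \ref{sec:pot} we couple the solid to a scalar potential and prove that the resulting problem is weakly dissipative. In Section \ref{sec:vort} we restore the terms that generate vorticity and solve \eqref{L0}--\eqref{L3}.

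\subsection{A weakly dissipative problem for the potential}\label{sec:pot}
Let $R$, $H$ and $F=(F^0,F^1)$ be flat, with $H=0$ if $\iota=0$. We look for a flat pair $(\phi,z)$ such that \eqref{L3} holds with $q=\phi_t$ and
\begin{equation}\label{P}
\int_{\Of}(\kappa\phi_t+H)_t\,\phi'+(M^{-1}\nabla\phi-R)\cdot\nabla\phi'=\int_\Gamma(\mathsf Tz)_t\,\phi'\quad\text{for all }\phi'\in H^1(\Of).
\end{equation}
We put $\varphi=\phi\circ\Theta$ and $u=(\varphi,z)$. Since $\Theta$ is fixed, the norms of $\phi$ and $\varphi$ are equivalent, uniformly in $\lambda$.

\begin{proposition}\label{prop:pot}
If $T$ is small and $\bx$ is close to $\bx^{\rm a}$, this problem has a unique flat solution. For $k\ge1$ and $\lambda\ge\lambda_k(K)$, it satisfies
\begin{equation}\label{estpot}
\tn u_k\lesssim\lambda^{-1}\tn{(R,H,F)}_k.
\end{equation}
\end{proposition}

\begin{proof}
\step1 Structure of the problem. The field $b$ is invariant under its own flow, so $\phi_t\circ\Theta=\varphi_t+b\cdot\nabla\varphi$. Take $\phi'=\varphi'\circ\Theta^{-1}$ with $\varphi'$ independent of time. Differentiating the identity $\int_\Gamma(\mathsf Tz)\phi'=\int_\Gamma(z\cdot N)\varphi'$, we get
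\[
\int_\Gamma(\mathsf Tz)_t\,\phi'=\int_\Gamma(z_t\cdot N)\varphi'-\int_\Gamma(z\cdot N)\,b\cdot\nabla\varphi'.
\]
When we add \eqref{P} and \eqref{L3}, the coupling terms are therefore
\begin{equation}\label{coupling}
\gamma(u_t,u')+\int_\Gamma\bigl((z'\cdot N)\,b\cdot\nabla\varphi+(z\cdot N)\,b\cdot\nabla\varphi'\bigr),
\end{equation}
where $u'=(\varphi',z')$ and $\gamma(u,u')=\int_\Gamma(\varphi\,z'\cdot N-\varphi'z\cdot N)$. The first term is antisymmetric, the second is symmetric, and both have coefficients independent of time.

We change variables by $\Theta$ in the fluid integrals and integrate $(b\cdot\nabla)^2$ by parts. The problem becomes
\begin{equation}\label{abs}
m(u_{tt},u')+g(u_t,u')+\gamma(u_t,u')+a(u,u')+l(u,u_t;u')=L^0(u')+L^1(u'),
\end{equation}
with the following properties.
\begin{itemize}
\item[--] The form $m$ is symmetric and $m(u,u)$ is comparable to $|u|^2$.
\item[--] The form $g$ collects the volume terms containing $\mathbf v\cdot\nabla z_t$ and $\kappa\,b\cdot\nabla\varphi_t$. We have $|g(u,u')|\lesssim[u]\,|u'|$. Since $\mathbf v$ and $b$ are tangent to the boundaries, we also have $|g(u,u)|\lesssim|u|^2$.
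\item[--] The form $a$ is symmetric and contains the integral in \eqref{coupling}. To make it symmetric, we add $\int\ell_0(z'):\nabla z$ to it and subtract this term in $l$.
\item[--] We have $|l(u,u_t;u')|\lesssim([u]+|u_t|)|u'|$. When $\iota=0$, the only fluid volume term on the left of \eqref{abs} is a symmetric form in $\nabla\varphi$ and $\nabla\varphi'$.
\item[--] The source $L^0$ comes from $H_t$ and $F^0$, and is bounded for $|\cdot|$. The source $L^1$ comes from $R$ and $F^1$, and is bounded for $[\cdot]$.
\end{itemize}
By \eqref{t0}, the principal coefficients of $a$ are uniformly close to those of $a_0$ if $T$ is small and $\bx$ is close to $\bx^{\rm a}$. We can thus use Lemma \ref{lem:garding}. After moving a multiple of $m$ from $l$ to $a$, we may assume that $a(u,u)$ is comparable to $[u]^2$.

If $\iota=0$, these seminorms do not control the mean of $\varphi$. Taking $u'=(0,\bar N)$ in \eqref{abs}, we obtain
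\begin{equation}\label{mean}
\int_\Gamma\varphi_t=-\mathfrak s(z,\bar N)-\int_\Gamma b\cdot\nabla\varphi+\int_{\Os}(F^0\cdot\bar N+F^1:\nabla\bar N),
\end{equation}
whose right-hand side is bounded by $|u_{tt}|+[u_t]+[u]+\|F\|_{L^2}$, up to a constant.

\step2 Energy estimate. Let $e(u)=[u]+|u_t|$. We take $u'=u_t$ in \eqref{abs}. The term $\gamma$ vanishes, and the other boundary term is an exact time derivative. Hence
\[
\frac{\rm d}{{\rm d}t}\Bigl(\tfrac12m(u_t,u_t)+\tfrac12a(u,u)-L^1(u)\Bigr)\lesssim e(u)^2+(\|L^0\|+\|L^1_t\|)\,e(u),
\]
where $L^0$ and $L^1$ are measured in the norms dual to $|\cdot|$ and $[\cdot]$. We multiply by $e^{-2\lambda t}$ and integrate. We bound $\lambda L^1$ and $L^1(T)$ in terms of $L^1_t$ by the elementary inequalities of Section \ref{sec:norms}. With $L^2_\lambda=L^2(0,T;e^{-2\lambda t}{\rm d}t)$ and $\lambda$ large, we find
\begin{equation}\label{energy}
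\|e(u)\|_{L^2_\lambda}\lesssim\lambda^{-1}\bigl(\|L^0\|_{L^2_\lambda}+\|L^1_t\|_{L^2_\lambda}\bigr).
\end{equation}
Together with \eqref{mean}, this proves uniqueness.

\step3 Time derivatives. We apply $\dt^{k-1}$ to \eqref{abs}. There is no commutator with $\gamma$. This is essential, because the traces that it would contain are not controlled by the energy. We put the commutators with $m$, $g$ and $l$ into $L^0$, and the commutator with $a$ into $L^1$. Their contribution to the right-hand side of \eqref{energy} is at most
\begin{equation}\label{comm}
C\lambda^{-1}\sum_{j=1}^k|\bc|_{k-j+3}\|e(\dt^{j-1}u)\|_{L^2_\lambda}.
\end{equation}
With $\mathcal D_k=\tn{(R,H,F)}_k$, it follows that
\begin{equation}\label{timeder}
\|e(\dt^{k-1}u)\|_{L^2_\lambda}\lesssim\lambda^{-1}(\tn u_k+\mathcal D_k).
\end{equation}

\step4 Existence. We use Galerkin's method in $H^1(\Of)\times H^1(\Os)$, with $n$-dimensional subspaces that contain $(0,\bar N)$. If $\iota=0$, we add $n^{-1}\int\varphi_{tt}\varphi'$ to \eqref{abs}. This makes the mass matrix invertible and only adds a nonnegative term to the energy. The approximate solutions are flat and satisfy \eqref{mean}, \eqref{energy} and its differentiated versions.

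The sum \eqref{comm} involves only energy norms, and its term $j=k$ is absorbed for large $\lambda$. By induction on $k$, the approximate solutions are bounded in $H^k(0,T;H^1)$ for every $k$. A weak limit solves \eqref{abs} and is flat with values in $H^1$. By elliptic regularity for the form $a$, if $u\in C^\infty([0,T];H^{n-1})$ with $n\ge2$, then $u\in C^\infty([0,T];H^n)$. Thus $u$ is smooth.

\step5 Space derivatives. Let $2\le n\le k$. We apply $\dt^{k-n}$ to \eqref{abs}, keep $a(\dt^{k-n}u,u')$ on the left-hand side, and use \eqref{E1}. If $\iota=0$, we use it for $\varphi$ minus its mean. The forms $m$, $g$ and $\gamma$ produce the norms of
\[
\dt^{k-n+2}(\iota\varphi,z)\ \text{ in }H^{n-2},\qquad\dt^{k-n+1}(\varphi,z)\ \text{ in }H^{n-1}.
\]
These have total order $k$ and fewer than $n$ space derivatives. If $\iota=0$, the mean of $\dt^{k-n+1}\varphi$ is estimated by \eqref{mean}, in terms of the left-hand side of \eqref{timeder} and of terms of lower order. In all the other terms, $u$ and the data carry fewer than $k$ derivatives, so \eqref{N1} bounds them by $\lambda^{-1}(\tn u_k+\mathcal D_k)$.

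Starting from \eqref{timeder}, an induction on $n$ gives $\|u\|_k\lesssim\lambda^{-1}(\tn u_k+\mathcal D_k)$. By \eqref{N2}, the same bound holds for $\tn u_k$, and \eqref{estpot} follows for $\lambda$ large.
\end{proof}

\begin{remark}
Suppose that $\iota=0$ and $R=0$. Then the fluid part of $a(u,u)$ is the quadratic form of a Dirichlet-to-Neumann map, evaluated at the trace of $\varphi$. This is the boundary energy of \cite{IL}. The slip adds to it the indefinite term $2\int_\Gamma(z\cdot N)\,b\cdot\nabla\varphi$, which is of the same order.
\end{remark}

\subsection{Existence theorem}\label{sec:vort}
We now return to the full linearized problem.

\begin{theorem}\label{th:lin}
Under Assumption \ref{ass}, there are $T>0$, a neighborhood $\mathcal U$ of $\bx^{\rm a}$ in $\mathbb X$ and an integer $r$ with the following property. For $\bx\in\mathcal U$ and flat sources $\mathbf f=(f_1,f_2,F)$, the problem \eqref{L0}--\eqref{L3} has a unique flat solution, and for all $k$
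\begin{equation}\label{tame}
\|(w,z,q)\|_{C^k}\lesssim\|\mathbf f\|_{C^{k+r}}+|\bc|_{k+r}\|\mathbf f\|_{C^r}.
\end{equation}
If $\mathbf f$ vanishes for $t\le T'$, so does the solution.
\end{theorem}

\begin{proof}
\step1 Reduction to $f_2=0$. Let $w^*$ be the gradient of a solution of a Neumann problem, chosen so that $\dv w^*=f_2$, $w^*\cdot N=0$ on $\Sf$, and $w^*\cdot N$ is constant on $\Gamma$. Choose $z^*$, depending linearly on $w^*$, with $\mathsf Tz^*=w^*\cdot N$, and put $q^*=-c_0\cdot w^*$. Subtracting $(w^*,z^*,q^*)$ removes $f_2$. It changes $f_1$ and $F$ by terms that satisfy an estimate of the form \eqref{tame}.

\step2 A fixed point problem. Put $\phi=\dt^{-1}q$. Integrating \eqref{L1} in time, we get the equivalent equation $w_t+M^{-1}\nabla\phi=R(w,\phi)$, where
\begin{multline*}
MR(w,\phi)=\dt^{-1}f_1+(M_t-B_1)w+\kappa\phi c_0\\
+\dt^{-1}\bigl((\dt B_1-M_{tt}-B_0)w-\phi(\kappa c_0)_t\bigr).
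\end{multline*}
Given a flat pair $(\underline w,\underline\phi)$, let $(\phi,z)$ be the solution provided by Proposition \ref{prop:pot} with $R=R(\underline w,\underline\phi)$ and $H=\kappa c_0\cdot\underline w$. Define
\[
w=\dt^{-1}(R-M^{-1}\nabla\phi).
\]
Then \eqref{P} says exactly that $\dv w=-\kappa\phi_t-H$ and that \eqref{L0} holds. The solutions of \eqref{L0}--\eqref{L3} are therefore the fixed points of the affine map $(\underline w,\underline\phi)\mapsto(w,\phi)$.

\step3 Contraction. Put $\mathcal D_k=\tn{(f_1,F)}_k+\tn{\underline w}_k+\iota\tn{\underline\phi}_k$. We have $\tn{(R,H,F)}_k\lesssim\mathcal D_k$, hence $\tn u_k\lesssim\lambda^{-1}\mathcal D_k$ by \eqref{estpot}.

The definition of $w$ appears to lose one derivative, and we now recover it. By \eqref{N1}, the expressions for $w_t$ and $\dv w$ give
\[
\|w_t\|_{k-1}+\|\dv w\|_{k-1}\lesssim\tn u_k+\lambda^{-1}\mathcal D_k\lesssim\lambda^{-1}\mathcal D_k.
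\]
By \eqref{L0} and the trace theorem, the norm of $w\cdot N$ in $L^2_\lambda H^{k-1/2}$ obeys the same bound. The potential does not appear in the vorticity equation
\[
\curl(Mw)=\dt^{-1}\curl(MR+M_tw),
\]
so that $\|\curl(Mw)\|_{k-1}\lesssim\lambda^{-1}(\mathcal D_k+\tn w_k)$. With \eqref{E2} and \eqref{N1}, we obtain $\|w\|_k\lesssim\lambda^{-1}(\mathcal D_k+\tn w_k)$. By \eqref{N2}, for $\lambda$ large depending on $k$ and $K$,
\begin{equation}\label{contr}
\tn w_k+\tn u_k\lesssim\lambda^{-1}\bigl(\tn{(f_1,F)}_k+\tn{\underline w}_k+\iota\tn{\underline\phi}_k\bigr).
\end{equation}

\step4 Conclusion. By \eqref{contr} applied to differences, the iterates starting from zero converge in every Sobolev norm. When $\iota=0$, the mean of $\phi$ converges by \eqref{mean}. The limit is flat and is the only fixed point. For it, \eqref{contr} and interpolation give
\[
\tn w_k+\tn u_k\lesssim\tn{(f_1,F)}_k\lesssim\|(f_1,F)\|_k+|\bc|_{k+3}\|(f_1,F)\|_1,
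\]
where $\lambda$ is now fixed in terms of $k$ and $K$. Since $q=\phi_t$, the estimate \eqref{tame} follows from \eqref{mean} and Sobolev's embedding. The uniqueness argument also applies on $[0,T']$, which proves the last assertion.
\end{proof}

\section{Local well-posedness of the nonlinear problem}\label{sec:main}
We state the main result in Section \ref{sec:state}, and deduce it from Theorem \ref{th:lin} in Section \ref{sec:proof}.

\subsection{Statement of the existence theorem}\label{sec:state}
\begin{theorem}\label{th:main}
Let $d\ge2$, and let the fluid be compressible or incompressible. Let $(v_{\rm f},v_{\rm s})$ be smooth compatible data satisfying Assumption \ref{ass}. Then there is $\tau>0$ such that \eqref{fluid}--\eqref{init} has a solution
\[
(\psi,p)\in C^\infty([0,\tau]\times\overline{\Of}),\qquad\eta\in C^\infty([0,\tau]\times\overline{\Os}).
\]
Any smooth solution with the same data coincides with it on their common interval of existence. If a sequence of compatible data converges to $(v_{\rm f},v_{\rm s})$ in $C^\infty$, then the corresponding solutions eventually exist on $[0,\tau]$ and converge in $C^\infty$.
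\end{theorem}

\begin{remark}
Compatible data with slip are plentiful. For instance, take a disk of unstressed solid at rest, surrounded by a steady circular flow whose pressure vanishes on $\Gamma$, with $\mathbf g=0$. Then modify $v_{\rm s}$ arbitrarily on a compact subset of the disk. More generally, $\partial\Os$ is non-characteristic for \eqref{solid}, so the higher order compatibility conditions are conditions on the higher normal derivatives of the initial deformation and velocity of the solid.
\end{remark}

\subsection{Proof of the existence theorem}\label{sec:proof}
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. \emph{Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space to another tame Fr\'echet space. Assume that $D\mathcal P(x)$ is bijective for every $x$, and that $(x,f)\mapsto D\mathcal P(x)^{-1}f$ is continuous and tame. Then $\mathcal P$ is locally invertible, and its local inverses are smooth and tame.}

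\step1 The setting. Let $\mathbb X_\flat$ be the space of flat elements of $\mathbb X$, and $\mathbb Y_\flat$ the space of flat functions with the same components as $\cF$. We grade these spaces by the $C^k$ norms. Seeley's extension operators exhibit them as tame direct summands of spaces of smooth functions on closed manifolds, so they are tame.

Nonlinear differential operators, compositions and inversion of diffeomorphisms are smooth tame maps \cite[Section II.2]{Ha}. The flow map $\beta\mapsto Y$ is tame by the composition estimate and Gronwall's lemma. Its derivative is
\[
\dot Y=\nabla Y\,\dt^{-1}\bigl((\nabla Y)^{-1}\dot\beta\circ Y\bigr),
\]
so it is smooth and tame by induction. It follows that $\cF$, the coefficients $\bc$, the transformation of the sources, and the change of unknowns \eqref{new} and its inverse are smooth tame maps.

For $(\bx,\by)$ near $(\bx^{\rm a},0)$ in $\mathbb X\times\mathbb X_\flat$, define
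\[
\mathcal P(\bx,\by)=\bigl(\bx,\cF(\bx+\by)-\cF(\bx)\bigr)\in\mathbb X\times\mathbb Y_\flat.
\]
The derivative of $\mathcal P$ is triangular. By Proposition \ref{prop:lin} and Theorem \ref{th:lin}, it is bijective and its inverse satisfies tame estimates. Applying \eqref{tame} to the difference of two solutions shows that this inverse is also continuous. Hence $\mathcal P$ is a diffeomorphism from an open neighborhood of $(\bx^{\rm a},0)$ onto a product $\mathcal O_1\times\mathcal O_2$, where $\mathcal O_2$ is a convex open neighborhood of $0$.

\step2 Existence. Let $\theta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $\cF(\bx^{\rm a})$ is flat, $f_\tau=-\theta(t/\tau)\cF(\bx^{\rm a})$ tends to $0$ in $\mathbb Y_\flat$ as $\tau\to0$. Fix $\tau<T/2$ with $f_\tau\in\mathcal O_2$, and put $(\bx^{\rm a},\by_1)=\mathcal P^{-1}(\bx^{\rm a},f_\tau)$. Then $\bx_1=\bx^{\rm a}+\by_1$ satisfies $\cF(\bx_1)=0$ on $[0,\tau]$. It has the required initial data because $\by_1$ is flat.

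\step3 Uniqueness. Let $\bx_2$ be another smooth solution with the same data. Let $t_0$ be the largest time up to which it agrees with $\bx_1$, and suppose that both solutions exist beyond $t_0$. The difference $\bx_2-\bx_1$ vanishes to infinite order at $t_0$; if $t_0=0$, this is Lemma \ref{lem:taylor}. Therefore
\[
\by_2=\by_1+\theta\bigl((t-t_0)/\varepsilon\bigr)(\bx_2-\bx_1)
\]
tends to $\by_1$ in $\mathbb X_\flat$ as $\varepsilon\to0$. For small $\varepsilon$, we thus have $\mathcal P(\bx^{\rm a},\by_2)=(\bx^{\rm a},\tilde f)$ with $\tilde f\in\mathcal O_2$, and $\tilde f=f_\tau$ on $[0,t_0+\varepsilon]$.

Consider the path $s\mapsto\mathcal P^{-1}(\bx^{\rm a},f_\tau+s(\tilde f-f_\tau))$ for $0\le s\le1$. Its derivative solves the linearized problem with a source that vanishes on $[0,t_0+\varepsilon]$. By Theorem \ref{th:lin}, this derivative vanishes there too. Hence $\bx_2=\bx_1$ on $[0,t_0+\varepsilon]$, a contradiction.

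\step4 Continuity. If compatible data converge, so do their Taylor coefficients, by Lemma \ref{lem:taylor}. The map that sends an element of $\mathbb X$ to its Taylor series at $t=0$ is onto by Borel's lemma, hence open. We can therefore choose approximate solutions $\bx^{\rm a}_n\to\bx^{\rm a}$. For large $n$ the pair $(\bx_n^{\rm a},-\theta(t/\tau)\cF(\bx_n^{\rm a}))$ belongs to $\mathcal O_1\times\mathcal O_2$, and the result follows from the continuity of $\mathcal P^{-1}$. \qed

\section{The critical slip speed}\label{sec:crit}
In this last section we make Assumption \ref{ass}(iii) explicit for isotropic solids and show that it cannot be improved. Suppose that at a point $y\in\Gamma$
\begin{equation}\label{lame}
\mathbb A_y[G]=\rs(c_p^2-2c_s^2)(\tr G)^2+\tfrac12\rs c_s^2|G+G^{\rm T}|^2,\qquad c_p\ge\sqrt2\,c_s>0.
\end{equation}
With $\alpha_p=(1-c^2/c_p^2)^{1/2}$ and $\alpha_s=(1-c^2/c_s^2)^{1/2}$, we define the impedances
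\[
Z_{\rm s}(c)=\rs c_s^2\,\frac{4\alpha_p\alpha_s-(1+\alpha_s^2)^2}{\alpha_p(1-\alpha_s^2)},\qquad Z_{\rm f}(v)=\frac{\rf v^2}{(1-v^2/c_{\rm f}^2)^{1/2}},
\]
for $|c|<c_s$ and $|v|<c_{\rm f}$; the singularity at $c=0$ is removable. The Rayleigh speed $c_R$ is the positive zero of $Z_{\rm s}$. The function $Z_{\rm f}$ is even, satisfies $Z_{\rm f}''>0$, and maps $[0,c_{\rm f})$ onto $[0,\infty)$. We put
\[
U_*=\max_{0\le c\le c_R}\bigl(c+Z_{\rm f}^{-1}(Z_{\rm s}(c))\bigr).
\]

\begin{theorem}\label{th:crit}
Assume \eqref{lame}. Then $U_*>c_R$, and the following hold.
\begin{enumerate}
\item[(i)] If $|U(y)|<U_*$, then Assumption \ref{ass}(iii) holds at $y$.
\item[(ii)] Consider the uniform flow of velocity $U$ in $\Pi^+$, along a homogeneous solid at rest in $\Pi^-$ satisfying \eqref{lame}, with $\mathbf g=0$. Suppose that $d\ge3$ and $|U|>U_*$, or that $d=2$ and $|U|-U_*$ is positive and small. Then there are a tangent unit vector $k$ and $c\in\mathbb C$ with $\operatorname{Im}c>0$ such that, for every $\omega>0$, the linearized equations have a nonzero solution proportional to $e^{i\omega(k\cdot x-ct)}$ that decays away from the interface.
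\end{enumerate}
\end{theorem}

\begin{proof}
\step1 The impedances. Let $k$ be a tangent unit vector, and put $\nu=-N$ and $s=x\cdot\nu$. The field
\[
z=\bigl((1+\alpha_s^2)(ik-\alpha_p\nu)e^{-\alpha_ps}-2i\alpha_p(\alpha_sk+i\nu)e^{-\alpha_ss}\bigr)e^{i(k\cdot x-ct)}
\]
is the sum of a pressure wave and a shear wave, and so solves the Lam\'e system. On $s=0$, a direct computation shows that its tangential traction vanishes and its normal stress is $Z_{\rm s}(c)\,z\cdot N$.

Let $c$ be real with $|c|<c_s$, and consider the Hermitian form
\[
\int_0^\infty\bigl(\mathbb A_y[\nabla z]-\rs c^2|z|^2\bigr){\rm d}s
\]
on fields of tangential frequency $k$. It is coercive on the subspace where $z\cdot N=0$ at $s=0$. To see this, extend the normal component oddly and the tangential ones evenly, and take the Fourier transform. The minimum of the form under the constraint $z\cdot N=1$ at $s=0$ is thus attained at a multiple of the above solution, and it equals $Z_{\rm s}(c)$.

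As an infimum of functions $A-Bc^2$ with $B\ge0$, the function $Z_{\rm s}$ is even, concave, and nonincreasing for $c\ge0$. It is positive at $0$ and negative near $c_s$, so $Z_{\rm s}'(c_R)<0$. Since $Z_{\rm f}^{-1}(h)\sim(h/\rf)^{1/2}$ as $h\to0$, we get $U_*>c_R$. Let $c_*$ be a point where the maximum defining $U_*$ is attained.

\step2 Stability. Take $V=(c_*/U_*)U$, and put $c=V\cdot k$ and $v=(U-V)\cdot k$. Then $|c|\le c_*$ and $|v|<U_*-c_*$, so that
\begin{equation}\label{ZZ}
Z_{\rm f}(v)<Z_{\rm f}(U_*-c_*)=Z_{\rm s}(c_*)\le Z_{\rm s}(c).
\end{equation}
We take the tangential Fourier transform in \eqref{stab}; by scaling, it suffices to consider the unit frequency $k$. We split $(z,\varphi)$ into the minimizers of the volume integrals with the given traces $z\cdot N$ and $\varphi$, and a remainder for which these traces vanish. The two parts are orthogonal for the form, and the form is coercive on the remainder. On the first part it equals
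\[
Z_{\rm s}(c)|z\cdot N|^2+\rf^{-1}(1-v^2/c_{\rm f}^2)^{1/2}|\varphi|^2+2\operatorname{Re}\bigl(iv\,\varphi\,\overline{z\cdot N}\bigr),
\]
which is positive definite by \eqref{ZZ}. All these bounds are uniform for $k$ in the unit sphere, and (i) follows.

\step3 Instability. Put $\mu=U\cdot k$. Consider a decaying potential flow in $\Pi^+$, proportional to $e^{i(k\cdot x-ct)}$, whose normal displacement at the interface is $z\cdot N$. Its pressure perturbation there is $-Z_{\rm f}(\mu-c)\,z\cdot N$. By Step 1, we obtain a mode whenever
\[
\Delta(c,\mu):=Z_{\rm s}(c)-Z_{\rm f}(\mu-c)=0.
\]
The function $\Delta$ is analytic near $(c_*,U_*)$, and the square roots have positive real parts there.

By the definition of $U_*$, we have $\Delta(c,U_*)\le0$ for real $c$ near $c_*$, with equality at $c_*$. At the point $(c_*,U_*)$ we therefore have $\Delta=\partial_c\Delta=0$, while
\[
\partial_c^2\Delta=Z_{\rm s}''-Z_{\rm f}''<0,\qquad\partial_\mu\Delta=-Z_{\rm f}'(U_*-c_*)<0.
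\]
In particular $Z_{\rm s}'(c_*)<0$, so $c_*\neq0$ and the field of Step 1 does not vanish for $c$ near $c_*$. For $\mu$ slightly larger than $U_*$, the Weierstrass preparation theorem gives two non-real conjugate roots close to $c_*$. If $d\ge3$, such a value of $\mu$ can be reached for any $|U|>U_*$ by choosing the direction $k$. The equations are invariant under the dilations $(t,x)\mapsto(\omega t,\omega x)$, which proves (ii).
\end{proof}

The growth rates $\omega\operatorname{Im}c$ are unbounded, so in case (ii) the linearized problem is ill-posed in the sense of Hadamard. We make no claim about nonlinear ill-posedness in that range.

\begin{thebibliography}{99}
\bibitem{ACVT} D. Al-Attar, O. Crawford, A. P. Valentine, J. Trampert, Hamilton's principle and normal mode coupling in an aspherical planet with a fluid core, Geophys. J. Int. 214 (2018).
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).
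\bibitem{AS} D. M. Ambrose, M. Siegel, Well-posedness of two-dimensional hydroelastic waves, Proc. Roy. Soc. Edinburgh Sect. A 147 (2017).
\bibitem{Be} T. B. Benjamin, The threefold classification of unstable disturbances in flexible surfaces bounding inviscid flows, J. Fluid Mech. 16 (1963).
\bibitem{BG} M. Boulakia, S. Guerrero, On the interaction problem between a compressible fluid and a Saint-Venant Kirchhoff elastic structure, Adv. Differential Equations 22 (2017).
\bibitem{CHWWY} R. M. Chen, J. Hu, D. Wang, T. Wang, D. Yuan, Nonlinear stability and existence of compressible vortex sheets in 2D elastodynamics, J. Differential Equations 269 (2020).
\bibitem{CS} D. Coutand, S. Shkoller, The interaction between quasilinear elastodynamics and the Navier--Stokes equations, Arch. Ration. Mech. Anal. 179 (2006).
\bibitem{HHP} M. V. de Hoop, S. Holman, H. Pham, On the system of elastic-gravitational equations describing the oscillations of the earth, preprint (2015).
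\bibitem{DWT} J. H. Duncan, A. M. Waxman, M. P. Tulin, The dynamics of waves at the interface between a viscoelastic coating and a fluid flow, J. Fluid Mech. 158 (1985).
\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{IL} T. Iguchi, D. Lannes, The 2D nonlinear shallow water equations with a partially immersed obstacle, arXiv:2306.15285.
\bibitem{Ko} H. Koch, Mixed problems for fully nonlinear hyperbolic equations, Math. Z. 214 (1993).
\bibitem{KT} I. Kukavica, A. Tuffaha, A free boundary inviscid model of flow-structure interaction, J. Differential Equations (2024).
\bibitem{LWZ} H. Li, W. Wang, Z. Zhang, Well-posedness of the free boundary problem in incompressible elastodynamics, J. Differential Equations 267 (2019).
\bibitem{Li} H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, Comm. Math. Phys. 260 (2005).
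\bibitem{McL} W. McLean, Strongly Elliptic Systems and Boundary Integral Equations, Cambridge University Press, 2000.
\bibitem{Se} D. Serre, Second order initial boundary-value problems of variational type, J. Funct. Anal. 236 (2006).
\bibitem{SN} Y. Shibata, G. Nakamura, On a local existence theorem of Neumann problem for some quasilinear hyperbolic systems of 2nd order, Math. Z. 202 (1989).
\bibitem{Tr} Y. Trakhinin, Well-posedness of the free boundary problem in compressible elastodynamics, J. Differential Equations 264 (2018).
\bibitem{WY} W. Wang, L. Yang, Global well-posedness for a damped two dimensional fluid--beam system, arXiv:2610.18310.
\end{thebibliography}

\end{document}
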